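\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{lemma*}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Torsion of elliptic curves over cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

For an elliptic curve $E$ over a number field $K$ of degree $d$, the order of $E(K)_\tors$ is bounded in terms of $d$, by Merel's theorem \cite{Me2}. Oesterl\'e's explicit form of it (\cite{DKSS} \S6) says that for a prime $l$,
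$$
  l \text{ divides } \#E(K)_\tors \quad\implies\quad l\le (1+3^{d/2})^2 .
$$
The true bound is expected to be $O_\eps(d^{1+\eps})$. No smaller exponent is possible, as curves with $j=0$ reach $l=3d+1$. Hindry and Silverman \cite{HS} obtained the expected exponent for curves with integral $j$-invariant, and Derickx and Stoll \cite{DS} deduce it in general from conjectures on analytic ranks of newforms. Over $\Q(\mu_p)$, subgroups of order $p$ and full $p$-torsion have been studied by Merel \cite{Me3} and Merel--Stein \cite{MS}. Here we establish the expected exponent for all elliptic curves over cyclotomic fields, and over any field with small residue fields above some odd prime:

\begin{theorem*}
For every $\eps>0$ there is a constant $C$ with the following properties. Let $E$ be an elliptic curve over a number field $K$ of degree $d$, and let $l$ be a prime dividing $\#E(K)_\tors$.
\begin{enumerate}
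\item
If $K=\Q(\mu_M)$, then $l\le Cd^{1+\eps}$. Moreover, the order $N$ of any torsion point of $E(K)$ satisfies $N\le C\gcd(N,M)\,d^{1+\eps}$.
\item
If $K=\Q(\mu_M)^+$, then $\#E(K)_\tors\le Cd^{1+\eps}$.
\item
If $q$ is an odd prime and all primes of $K$ above $q$ have norm at most $Q$, then
$l\le\max\bigl(Cd^{1+\eps},\,(1+\sqrt Q)^2\bigr)$.
\end{enumerate}
\end{theorem*}

Parts (1) and (2) use the Riemann hypothesis for Dirichlet $L$-functions. Its proof, due to Alp\"oge and Claude, was announced in November 2026 \cite{Alp} and is written out in the preprint \cite{Liu} (Thm.\ 1.1). We need only the standard consequence (\cite{Dav} Ch.\ 20) that for fixed $\eps$ and all large $M$,
\begin{equation*}
  \#\{q\le x \text{ prime},\ q\equiv a \bmod M\}\ \ge\ \frac{x}{2M\log x}
  \qquad (x=M^{2+\eps},\ a=\pm1).
  \tag{$*$}
\end{equation*}
Nothing else depends on that work, and the closing remark says what holds without it. Implied constants below depend only on $\eps$, and $\tau$ is the divisor function.

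\begin{proof}
Call an embedding of $\mu_N$ in an elliptic curve \emph{toric} at a prime $\mathfrak q$ if the curve has split multiplicative reduction there and the image is the group of $N$th roots of unity in the Tate parametrisation. The proposition below shows that $N\ll d^{1+\eps}$ as soon as some embedding over $K$ is toric at all primes above an odd prime $q\nmid N$. So our task is to produce such embeddings.

Let $P\in E(K)$ have order $N>4$. The Weil pairing identifies $E[N]/\dia P$ with $\mu_N$, giving an embedding $\iota:\mu_N\to E/\dia P$ over $K$. Let $\mathfrak q\nmid N$ be a prime of $K$ of norm $R$, and suppose that
\begin{equation*}
  N\nmid 2m \quad\text{for all integers $m$ with } |m-R-1|\le 2\sqrt R .
  \tag{$\dagger$}
\end{equation*}
Then the reduction of $E$ at $\mathfrak q$ is not good, by Hasse's bound. It is not additive or non-split multiplicative either, since these would give $N\le4$ and $N\mid 2(R+1)$ respectively. So $E$ is a Tate curve over $K_{\mathfrak q}$. Its roots of unity meet $\dia P$ in a group of order dividing $\gcd(N,R-1)$. Hence the image of its $N$th roots of unity in the cyclic group $E[N]/\dia P$ contains the subgroup of order
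$$
  N'=N/\gcd(N,R-1).
$$
Isogenies of Tate curves take roots of unity to roots of unity, so the restriction of $\iota$ to $\mu_{N'}$ is toric at $\mathfrak q$.

\smallskip

(3) If $l>(1+\sqrt Q)^2$, then $l\ne q$, and $(\dagger)$ holds for $N=l$ at every prime above $q$, with $N'=l$. So $l\ll d^{1+\eps}$.

\smallskip

(1), (2) Put $a=1$ in case (1) and $a=-1$ in case (2), so that the primes $q\equiv a\bmod M$ split completely in $K$. Let $g=\gcd(a-1,M,N)$. We will show that
$$
  N\le gM^{1+3\eps}\qquad\text{for $\eps\le\tfrac12$ and $M$ large in terms of $\eps$}.
$$
This is enough, because $\eps$ is arbitrary, $M\ll d^{1+\eps}$, and Merel's theorem covers bounded $M$. In (1), a prime dividing $M$ is at most $d+1$. In (2), we have $g\le2$, and $E(K)_\tors$ has a cyclic subgroup of index at most 2 since $K$ is real.

Suppose that $N>gM^{1+3\eps}$. If $N>M^8$, it has a divisor greater than $M^4$ which is either prime or at most $M^8$, and we replace $P$ by a multiple of that order. The supposed inequality still holds, and now $\tau(N)\ll M^{\eps/2}$. From the primes counted in $(*)$ we discard three kinds.

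First, at most $\tau(2N)$ of them divide $2N$.

Second, if $(\dagger)$ fails for $R=q$, then $q+1$ is within $2\sqrt x$ of a positive multiple of $N/2$. There are $O(x/N)$ relevant multiples. As $\sqrt x\ge M$, each accounts for $O(\sqrt x/M)$ integers congruent to $a$ modulo $M$. The total is $O(x/M^{1+2\eps})$.

Third, suppose that $h=\gcd(N,q-1)$ exceeds $gM^{\eps}$. Then $\gcd(h,M)$ divides $g$, so for given $h$ the prime $q$ lies in one class modulo $\operatorname{lcm}(h,M)>M^{1+\eps}$. Summing over $h\mid N$ gives $O(x/M^{1+\eps/2})$ such primes.

By $(*)$, some prime $q$ remains. For it $N'>M^{1+2\eps}$, and $\mu_{N'}\to E/\dia P$ is toric at all primes above $q$. As $d\le M$, this contradicts the next proposition for large $M$.
\end{proof}

\begin{proposition*}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$, and let $q\nmid 2N$ be a prime. If an embedding $\iota:\mu_N\to E$ over $K$ is toric at every prime above $q$, then $N\ll d^{1+\eps}$.
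\end{proposition*}

\begin{proof}
We follow the formal immersion argument of Mazur \cite{Maz}, Kamienny \cite{Kam} and Merel \cite{Me2}, in the version for $X_1(N)$ due to Parent (\cite{Pa2}, see also \cite{DKSS}). The new ingredient is the lemma below. Suppose that $N\ge Cd^{1+\eps}$ with $C$ large.

Let $X$ be the model of $X_1(N)$ over $\Z[1/N]$ that classifies elliptic curves with an embedding of $\mu_N$. The cusp $\infty$ and its images under the diamond operators $\dia\delta$ are rational. Let $J$ be the Jacobian, and $\T$ the ring generated by all the $T_n$ and $\dia\delta$. The regular differentials on $X$ over $\Z_{(q)}$ are the weight 2 cusp forms with Fourier coefficients $a_n(f)\in\Z_{(q)}$, and every homomorphism $\T\to\Z$ of additive groups is $T\mapsto a_1(Tf)$ for one such form (\cite{DI} \S12). We let $\T$ act on homology so that $\int_{T\gamma}f=\int_\gamma Tf$.

Write $\e=\{0,\infty\}\in H_1(X,\text{cusps};\Z)$, and let $r\ll\log N$ be the least prime not dividing $N$. The operator $T_r$ acts as $r+\dia r$ on the cusp $\infty$, and as $1+r\dia r$ on the cusp $0$. So
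$$
  \theta=(T_r-r-\dia r)(T_r-1-r\dia r)
$$
takes $\e$ into $H_1(X,\Z)$. Let $I\subset\T$ be the annihilator of $\theta\e$, and put $J'=J/IJ$.

If a newform $f$ of level dividing $N$ has $L(f,1)=0$, then so do its conjugates, by Shimura's theorem. The idempotent of $\T\otimes\Q$ attached to their Galois orbit then kills $\theta\e$. So all simple factors of $J'$ belong to newforms with non-zero central value, and $J'(\Q)$ is finite by Kato's theorem (\cite{Kat} Cor.\ 14.3). Since $q$ is odd, the cotangent space of $J'$ over $\Z_{(q)}$ consists of all the forms over $\Z_{(q)}$ killed by $I$ (\cite{Maz} Cor.\ 1.1).

Let $D\in X^{(d)}(\Q)$ be the sum of the images of $(E,\iota)$ under the $d$ embeddings of $K$ in $\bar\Q$. By hypothesis, $D$ has the same reduction modulo $q$ as a divisor
$$
  D_0=\sum_i n_i\dia{\delta_i}\infty,\qquad \sum_i n_i=d,
$$
with the $\delta_i$ distinct in $(\Z/N\Z)^\times/\pm1$. We claim that the classes
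$$
  \dia{\delta_i}T_n\theta\e\qquad(1\le n\le n_i)
$$
are linearly independent in $H_1(X,\F_q)$. Indeed, expand a non-trivial relation using $T_rT_n=T_{rn}+r\dia rT_{n/r}$, where the last term is absent if $r\nmid n$. The result is a relation among the $\dia{r^j\delta_i}T_m\e$ with $0\le j\le2$ and $m\le r^2n_i$. It is non-trivial: if $n$ is the largest index that occurs, then $\dia{\delta_i}T_{r^2n}\e$ inherits the coefficient of $\dia{\delta_i}T_n\theta\e$. This contradicts the lemma, applied with $3r^2d$ and $\eps/2$ in place of $d$ and $\eps$.

Now consider the map $\Phi:X^{(d)}\to J'$ that sends a divisor to the class of its difference with $D_0$. As local parameters at $D_0$ take the elementary symmetric functions $s_{i,1},\dots,s_{i,n_i}$ in $n_i$ copies of the Tate parameter at $\dia{\delta_i}\infty$. By Newton's identities, the cotangent map of $\Phi$ at $D_0$ is
$$
  f\longmapsto\sum_i\sum_{n\le n_i}(-1)^{n-1}a_1(\dia{\delta_i}T_nf)\,ds_{i,n}.
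$$
Every homomorphism $\psi:H_1(X,\Z)\to\Z$ gives a form $f$ with $a_1(Tf)=\psi(T\theta\e)$ for all $T\in\T$, and $I$ kills this form. By the claim, the cotangent map is therefore surjective modulo $q$. In other words, $\Phi$ is a formal immersion at the reduction of $D_0$.

The point $\Phi(D)$ is torsion and reduces to zero modulo the odd prime $q$, so $\Phi(D)=0=\Phi(D_0)$. Hence $D=D_0$, which is absurd as $(E,\iota)$ is not a cusp.
\end{proof}

It remains to prove the linear independence. For $T_1\e,\dots,T_d\e$ on $X_0(N)$, Parent \cite{Pa1} proved it modulo every prime for prime powers $N\gg d^6$, and VanderKam \cite{Van} proved it in characteristic zero for $N\gg d^{2+\eps}$. Like Parent, we look for paths in Manin's presentation that avoid the support of a relation. We find them by counting, among runs of Euclid's algorithm.

\begin{lemma*}
Let $\delta_1,\delta_2,\dots$ be distinct elements of $(\Z/N\Z)^\times/\pm1$, and let $n_1,n_2,\dots$ be positive integers with sum at most $d$. If $N\ge Cd^{1+\eps}$ with $C$ large in terms of $\eps$, then the classes $\dia{\delta_i}T_n\e$ with $1\le n\le n_i$ are linearly independent in $H_1(X_1(N),\mathrm{cusps};\F)$ for every field $\F$.
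\end{lemma*}

\begin{proof}
Let $\mathcal P$ be the set of pairs $(x,y)\in(\Z/N\Z)^2$ with $\gcd(x,y,N)=1$, taken up to sign. Put $(x,y)S=(y,-x)$ and $(x,y)U=(y,-x-y)$. By Manin's theorem (\cite{Man}, \cite{Me1}), the homology is the space with basis $[z]$, $z\in\mathcal P$, modulo the relations
$$
  [z]+[zS]=0,\qquad [z]+[zU]+[zU^2]=0 .
$$
Here $\e=[0,1]$ and $\dia\delta[x,y]=[\delta x,\delta y]$. By Merel's formula (\cite{Me1} Prop.\ 20), $T_n\e$ is the sum of the symbols $[c,c']$ over the integer matrices $\mat abc{c'}$ of determinant $n$ with $a>b\ge0$ and $c'>c\ge0$, pairs outside $\mathcal P$ being omitted. These matrices have $n\ge a+c'-1$. So $0\le c<c'\le n$, and for each $c<n$ there is exactly one matrix with $c'=n$.

Suppose that there is a non-trivial relation. Discarding some $i$ and decreasing the $n_i$, we may assume that every $\dia{\delta_i}T_{n_i}\e$ occurs in it. We may also assume that $n=n_1$ is the largest of the $n_i$, and that $\delta_1=1$. Let $\lambda\ne0$ be the coefficient of $T_n\e$. The boundaries of the $\dia{\delta_i}\e$ have disjoint supports, so $n\ge2$.

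Merel's formula turns the relation into a formal sum $\sum\xi(z)[z]$ which vanishes in homology. The function $\xi$ is supported on the union $B$ of the boxes
$$
  B_i=\{(\delta_iu,\delta_iv):\ |u|,|v|\le n_i\},
$$
each of which is stable under swapping the coordinates and changing their signs. By Manin's presentation, $\xi$ is the sum of a $U$-invariant function $F$ and an $S$-invariant one. Therefore
\begin{equation*}
  F(z)-F(zS)=\xi(z)-\xi(zS).
  \tag{i}
\end{equation*}
For $z=(x,y)$, the $U$-invariance gives $F(zS)=F(x,y-x)=F(x-y,y)$. So
\begin{equation*}
  F(x,y)=F(x,y-x)=F(x-y,y)\qquad\text{for }(x,y)\notin B.
  \tag{ii}
\end{equation*}

\smallskip

\emph{Step 1: $F$ is constant on most pairs.}
Put $\eta=\sqrt{d/N}$, which is at most a fixed negative power of $N$. Let $\mathcal B$ be the set of residues $\delta_iu$ with $|u|\le n_i$, so $\#\mathcal B\le3d$. Call $x\in\Z/N\Z$ \emph{good} if $x\notin\mathcal B$ and $\gcd(x,N)\le1/\eta$. All but $O(\eta N\tau(N))$ residues are good.

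If $x\notin\mathcal B$, then by (ii) both $F(x,y)$ and $F(y,x)$ depend only on $y$ modulo $\gcd(x,N)$. In particular, $F$ is constant on pairs of units outside $\mathcal B$. Subtracting a constant from $F$, we may assume that it vanishes there. If $x$ is good and $(x,y)\in\mathcal P$, then the class of $y$ modulo $\gcd(x,N)$ contains at least $\eta\varphi(N)>3d$ units of $\Z/N\Z$. So it contains a unit $y'\notin\mathcal B$. The functions $F(\cdot,y')$ and $F(y',\cdot)$ are constant, hence zero. Thus
\begin{equation*}
  F(x,y)=F(y,x)=0\qquad\text{if $x$ is good.}
  \tag{iii}
\end{equation*}

\smallskip

\emph{Step 2: paths to good residues.}
Put $A=\lfloor N/(8n)\rfloor$, so that $N\ll nA$. Consider the triples $(c,a,b)$ with
$$
  1\le c<n,\qquad 1\le a,b\le A,\qquad \gcd(c,n)=\gcd(a,b)=1 .
$$
There are $\gg\varphi(n)A^2$ of them. By Euclid's algorithm, $\binom ab$ is the first column of a product of matrices $\mat1101$ and $\mat1011$ whose entries are at most $A$. Fix such a product, and let $g_0=1,g_1,\dots,g_t$ be its initial partial products. Their entries also lie in $[0,A]$. The pairs
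$$
  z_j=(c,n)g_j
$$
have coprime entries in $[1,N/4]$, and $z_{j-1}$ is obtained from $z_j$ by subtracting one entry from the other. The first entry of $z_t$ is $ac+bn$. For $j\ge1$ some entry of $z_j$ exceeds $n$, so $z_j\notin B_1$.

Say that the triple \emph{fails} if $ac+bn$ is not good, or if some $z_j$ with $j\ge0$ lies in a box $B_i$ with $i\ne1$. If it does not fail, then (ii) and (iii), applied to the path $z_j$ and to the path with the coordinates swapped, give
\begin{equation*}
  F(c,n)=F(n,c)=0,\qquad\text{and}\qquad (c,n)\notin B_i\ \text{ for }i\ne1 .
  \tag{iv}
\end{equation*}

\smallskip

\emph{Step 3: few triples fail.}
Given $a$ and the value of $ac+bn\in[1,N/4]$, there are at most $\gcd(a,n)$ choices for $c$, and these determine $b$. As $\sum_{a\le A}\gcd(a,n)\le A\tau(n)$, the number of triples for which $ac+bn$ is not good is
$$
  \ll \eta N\tau(N)\cdot A\tau(n)\ll \eta\,\tau(N)\tau(n)\,nA^2 .
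$$

Now fix $i\ne1$, and suppose that $z_j\equiv\delta_i(u,v)\bmod N$ with $|u|,|v|\le n_i$. Put $w=(\alpha,\beta)=(u,v)g_j^{-1}$. In the maximum norm,
$$
  \|w\|\le2n_iA\le N/4,\qquad w\equiv\delta_i^{-1}(c,n)\bmod N .
$$
So $w$ is non-zero and is determined by $c$, while $\beta$ does not depend on $c$. We have $\binom ab=g_j\binom{a'}{b'}$ with $a',b'\ge0$ and $a'+b'\le a+b$. Hence
$$
  |a\alpha+b\beta|=|a'u+b'v|\le2n_iA .
$$
For given $c$, the number of pairs $(a,b)$ satisfying this inequality is at most
$$
  A\Bigl(1+\frac{4n_iA}{\|w\|}\Bigr)\le\frac{6n_iA^2}{\|w\|}.
$$

To sum this over $c$, note first that $w$ is not proportional to $(c,n)$. Otherwise $w=m(c,n)$ for an integer $m\ne0$, and $(u,v)=mz_j$. As $\|z_j\|\ge n\ge n_i$, this forces $m=\pm1$, and so $\delta_i=\pm1$, contrary to $i\ne1$. Next, choose an integer $\rho\equiv\delta_i^{-1}\bmod N$ and write $w=\rho(c,n)-N(\alpha_0,\beta_0)$. Then $\beta_0$ does not depend on $c$, and
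$$
  k=n\alpha_0-c\beta_0=\frac{c\beta-n\alpha}{N}
  \qquad\text{satisfies}\qquad 0<|k|\le\frac{2n\|w\|}{N}\le \frac n2 .
$$
With $h=\gcd(\beta_0,n)$, the integer $k$ is a multiple of $h$, and each value of $k$ comes from at most $h$ values of $c$. So, summing over those $c$ that occur,
$$
  \sum_c\frac1{\|w\|}\ \le\sum_{0<|k|\le n/2,\ h\mid k}\frac{2nh}{N|k|}\ \ll\ \frac{n\log N}{N}.
$$
Thus the box $B_i$ causes $O(n_inA^2\log N/N)$ failures, and all the boxes with $i\ne1$ together cause $O(\eta^2nA^2\log N)$.

Since $\tau(N)$, $\tau(n)$ and $n/\varphi(n)$ are all $N^{o(1)}$, fewer than half of the triples fail when $C$ is large.

\smallskip

\emph{Step 4: conclusion.}
Every $c$ belongs to the same number of triples, so (iv) holds for more than half of the values of $c$. Choose $c$ so that it holds for both $c$ and $n-c$. Then none of the pairs
$$
  (c,n),\qquad (n,-c),\qquad (c-n,n),\qquad (n,n-c)
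$$
lies in a box $B_i$ with $i\ne1$. By Merel's formula, $\xi$ takes the value $\lambda$ on the first of them and vanishes on the other three. Applying (i) to $(c,n)$ and to $(c-n,n)$, we find that
$$
  F(c,n)-\lambda=F(n,-c)=F(c-n,n)=F(n,n-c).
$$
By (iv) this says that $\lambda=0$, a contradiction.
\end{proof}

\begin{remark*}
For each $\eps$, the Bombieri--Vinogradov theorem (\cite{Dav} Ch.\ 28) gives $(*)$ for all $M$ outside a set of density zero. So for these $M$, parts (1) and (2) do not rely on \cite{Alp,Liu}. The same is true of the bound on $l$ in (1) when $M$ is any power of an odd prime $p$: take $q=Q=p\le d+1$ in (3). Part (3) also gives $l\ll d^{1+\eps}$ for many non-abelian fields, for instance all those in which 3 is totally split or totally ramified.

We do not know how to remove the factor $\gcd(N,M)$ from (1). It arises because points of order dividing $M$ can reduce to cusps other than the $\dia\delta\infty$. Nor do we obtain the expected exponent for arbitrary number fields, where a suitable prime $q$ need not exist.
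\end{remark*}

\end{document}
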